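# The Asymptotic Dimension of Hadamard Manifolds of Bounded Curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we show that an $n$-dimensional Hadamard manifold with sectional curvature bounded below has asymptotic dimension exactly $n$. The same then holds for the fundamental group of every closed nonpositively curved $n$-manifold. Our proof uses convex functions supported at moving base points to construct covers of bounded multiplicity, and then lowers the multiplicity by rounding an obstruction cochain. In addition, the second step shows that the asymptotic dimension of a finitely generated group is either infinite or at most its cohomological dimension plus one. For closed triangulated aspherical $n$-manifolds, it is either infinite or equal to $n$.

**Keywords.** asymptotic dimension, Hadamard manifold, convex analysis, cohomological dimension

**AMS subject classifications.** 20F69, 53C23, 51F30, 52A41

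## 1 Introduction

A basic large-scale invariant of metric spaces and groups is the asymptotic dimension introduced by Gromov [Gr]. Much of the interest in it comes from Yu's work on the Novikov conjecture [Y1]. We refer to [BD] for a survey.

The asymptotic dimension of an $n$-dimensional Hadamard manifold is at least $n$. It is a question going back to [Gr] whether $n$ is the true value, above all for universal covers of closed manifolds. The answer is positive for $n\le3$ [JL]; see [PS] for three-dimensional CAT(0) manifolds. In higher dimensions, published results require additional structure, such as pinched negative curvature or homogeneity [Gr, CG, LS]. Sharp bounds are also known for hyperbolic groups [BL] and CAT(0) cube complexes [Wr]. For general CAT(0) groups, the recent paper [BCGO] lists even finiteness as open.

Finiteness alone would not determine the value. Dranishnikov [Dr] showed that cohomological dimension is a lower bound for groups of finite type. He also characterized asymptotic dimension, when it is finite, through a bounded variant of cohomology. We are not aware of a general upper bound in terms of ordinary cohomological dimension. Such a bound must allow an infinite alternative, even for aspherical manifolds [Sa].

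Part of our construction resembles an idea of Silva Louzeiro, Bergmann and Herzog [SBH]. They recover convex functions from the substitutes $q\mapsto\langle\xi,\log_pq\rangle$ for linear functions by letting the base point $p$ move, and they find a suitable $p$ by a nearest-point argument. The resemblance appears in two places. First, a random walk approaches a point $x$ by following $\log_px$ from its current position $p$, which produces measures that vary slowly with $x$. Second, we average convex functions against these measures and pass to the sets where the Fenchel–Young inequality at a proximal base point is almost an equality. After boundedly many repetitions, these sets are almost Euclidean.

In this paper we prove that
$$\operatorname{asdim}\mathcal M=\dim\mathcal M$$
for every Hadamard manifold $\mathcal M$ with sectional curvature bounded below (Theorem 4.5). The construction above gives a large finite upper bound. The exact value then follows from a reduction theorem (Theorem 4.4).

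The reduction theorem also applies outside nonpositive curvature. It gives $\operatorname{asdim}G\le\operatorname{cd}G+1$ for every finitely generated group of finite asymptotic dimension. For the mapping class group in genus $g\ge2$, this replaces the quadratic upper bound of [BHS] by $4g-4$, which is within one of the known lower bound.

Several ingredients have earlier models. The estimate for the random walk is Kakutani's product argument [Ka], and a similar square summability appears in [GK]. Splitting along affine Busemann functions is modelled on [AB, CL]. Our covers are related to the long thin covers of [BLR, KR] and to the finite union theorem [BD]. The use of bounded obstruction cochains is due to [Dr], and rounding a real cochain is a familiar device in bounded cohomology; see [Ge].

Section 2 collects the background. In Section 3 we construct covers of bounded multiplicity. Section 4 lowers the multiplicity and contains the main theorem and its applications. Section 5 closes with some remaining questions.

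## 2 Preliminaries on Asymptotic Dimension and Nonpositive Curvature

All balls $B(x,r)$ are closed. A map is *$\delta$-isometric* if it changes distances by at most $\delta$. The *$r$-components* of a pseudometric space are the classes of the equivalence relation generated by pairs at distance at most $r$.

### 2.1 Asymptotic Dimension

**Definition 2.1** ([Gr]). A metric space $X$ satisfies $\operatorname{asdim}X\le N$ if, for every $r>0$, it has a cover by sets of uniformly bounded diameter such that each set of diameter at most $r$ meets at most $N+1$ of them.

Equivalently, for every $r$, the space $X$ is a union of $N+1$ sets whose $r$-components are uniformly bounded. Asymptotic dimension is invariant under quasi-isometries. Both facts can be found in [BD].

**Theorem 2.2** ([Dr]). *If a group $G$ has a finite classifying space, then $\operatorname{cd}G\le\operatorname{asdim}G$.*

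### 2.2 Geometry of Hadamard Spaces

A Hadamard space is a complete CAT(0) space. We write $\gamma_{pq}\colon[0,1]\to X$ for the geodesic from $p$ to $q$. The following inequalities are standard [Ba, BH]:
$$d(\gamma_{pq}(t),\gamma_{p'q'}(t))\le(1-t)\,d(p,p')+t\,d(q,q'),\tag{2.1}$$
$$d^2(o,\gamma_{pq}(t))\le(1-t)\,d^2(o,p)+t\,d^2(o,q)-t(1-t)\,d^2(p,q),\tag{2.2}$$
$$d^2(p,q')+d^2(q,p')-d^2(p,p')-d^2(q,q')\le2\,d(p,q)\,d(p',q').\tag{2.3}$$
By (2.2), almost isometric maps *almost preserve geodesics*. More precisely, let $\Theta$ be a $\delta$-isometric map between subsets of Hadamard spaces, with $\delta\le1$. If $c$ is within $\delta$ of $\gamma_{pq}(t)$, then $\Theta(c)$ is within $C\sqrt\delta$ of $\gamma_{\Theta(p)\Theta(q)}(t)$. Here $C$ depends only on an upper bound for $d(p,q)$.

**Theorem 2.3** ([BH, II.9.3]). *Consider asymptotic rays issuing from distinct points $p,q$ of a Hadamard space. Their angles with the segment $[p,q]$ have sum at most $\pi$. In the case of equality, the rays and the segment bound a flat, possibly degenerate, half-strip with these angles.*

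**Definition 2.4.** A Hadamard space $X$ is *tame* if the following conditions hold.

- **(T1)** For all $R,\delta>0$, there is a uniform bound on the size of $\delta$-separated subsets of $R$-balls.
- **(T2)** There is $n_0$ such that, for all $R,\tau>0$, there is $\lambda>0$ for which every $R$-ball is a union of $n_0+1$ sets whose $\lambda$-components have diameter at most $\tau$.

**Example 2.5.** A Hadamard manifold with curvature bounded below is tame, because its exponential maps are uniformly bi-Lipschitz on $R$-balls. A proper cocompact Hadamard space of finite covering dimension is also tame. Indeed, every $R$-ball can be moved into one fixed compact set. This set is covered by $\dim X+1$ finite families, each consisting of disjoint closed sets of diameter at most $\tau$.

**Theorem 2.6** ([Bo]; see also [At, BDG]). *A complete Riemannian manifold with bounded sectional curvature and positive injectivity radius is bi-Lipschitz homeomorphic to a simplicial complex with bounded vertex degrees and regular Euclidean simplices of unit side length.*

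### 2.3 Convex Analysis on Hadamard Manifolds

For a convex function $F$ on a Hadamard manifold, the conjugate of [SBH] is
$$F^*(p,\xi)=\sup_q\{\langle\xi,\log_pq\rangle-F(q)\}.$$
It satisfies $F^*(p,\xi)=-F(p)$ precisely when $\xi\in\partial F(p)$.

Suppose that $p$ minimizes $G=F+d^2(\cdot,a)/(2\lambda)$. Then $\xi=[\log_pa]^\flat/\lambda$ is a subgradient at $p$, and the comparison law of cosines gives
$$0\le F(q)+F^*(p,\xi)-\langle\xi,\log_pq\rangle\le G(q)-G(p).$$
Thus $F$ almost agrees with its supporting function on low sublevel sets of $G$. These are the sets we use in Section 3.2. We work directly with $G$, since the sets have to be iterated and are not manifolds.

## 3 Covers from Convex Functions on Hadamard Spaces

Throughout this section, $X$ is a tame Hadamard space and $\mathcal N\subset X$ is a maximal $1$-separated set.

### 3.1 Slowly Varying Measures

We begin with a form of property A in the sense of [Y2].

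**Proposition 3.1.** *For all $r,\varepsilon>0$, there are $S>0$ and probability measures $\mu_x$ on $\mathcal N\cap B(x,S)$, $x\in X$, such that $\|\mu_x-\mu_y\|_1\le\varepsilon$ whenever $d(x,y)\le r$.*

*Proof.* We may take $r$ to be an integer. Let $N_0$ bound the number of points of $\mathcal N$ in a ball of radius $2$. For $u\in X$, let $\beta_u\in\ell^2(\mathcal N)$ be the normalization of $q\mapsto(2-d(u,q))_+$. Before normalization this vector has norm at least $1$. Hence
$$\langle\beta_u,\beta_v\rangle\ge1-N_0\,d^2(u,v).$$

Let $u_x(p)$ be the point of $[p,x]$ at distance $\min\{3,d(p,x)\}$ from $p$. The *$x$-walk* starts at a fixed point $p_0\in\mathcal N$ and moves from $p$ to $q$ with probability $\beta_{u_x(p)}(q)^2$. As long as $d(p,x)\ge3$, each step has length less than $5$ and decreases the distance to $x$ by more than $1$.

Fix an integer $T\ge2r+3$, and put $p_j=p_0$ for $j<0$. Let $J_x$ be the first $j\ge0$ with $d(p_j,x)\le T$. Define $\mu_x$ as the law of $p_{J_x-I}$ for the $x$-walk, where $I$ is independent and uniform on $\{0,\dots,T-1\}$. This measure is supported in $B(x,6T)$.

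Now let $d(x,y)\le r$. Stop both walks when they first enter $B(x,T-r)$, and let $P_x,P_y$ be the laws of the stopped paths. Both $J_x$ and $J_y$ occur no later than this stopping time. Along the $x$-walk we have $|J_x-J_y|\le2r$. Therefore
$$\|\mu_x-\mu_y\|_1\le4r/T+\|P_x-P_y\|_1.$$

At a point $p$ with $t=d(p,x)>T-r$, inequality (2.1) gives $d(u_x(p),u_y(p))\le6r/t$. Let $A(p)$ be the sum of $\sqrt{P_xP_y}$ over stopped paths, when both walks start at $p$. Then $A=1$ on $B(x,T-r)$, and elsewhere
$$A(p)=\sum_q\beta_{u_x(p)}(q)\,\beta_{u_y(p)}(q)\,A(q).$$
Only points with $d(q,x)<t-1$ contribute. Induction on $\lceil t\rceil$ yields
$$A(p)\ge1-36N_0r^2\sum_{T-r\le j<t}j^{-2}\ge1-\frac{36N_0r^2}{T-r-1}.$$
By Cauchy–Schwarz, $\|P_x-P_y\|_1^2\le8(1-A(p_0))$. It remains to take $T$ large. ∎

### 3.2 Fields of Convex Sets

By (T1), there is an integer $m\ge1$ such that $X$ contains no $m+1$ points with all mutual distances in $(1,2)$. We call any metric space with this property *thin*. Thinness passes to subspaces, completions and ultralimits.

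**Definition 3.2.** A pair $(i,Z)$ is *admissible* if $Z$ is a Hadamard space and either $Z$ is a point or $\mathbb R^i\times Z$ is thin.

The pair $(0,X)$ is admissible. If $(m,Z)$ is admissible, then $Z$ is a point, since $\mathbb R^m$ is not thin.

**Definition 3.3.** Consider points and sets $a_x\in C_x\subset X$, $x\in X$, with $\sup_xd(x,a_x)<\infty$. Write $C_x^R=C_x\cap B(a_x,R)$. They form an *$(R,\delta)$-field of order $i$* if the following hold whenever $d(x,y)\le R$.

- **(F1)** $d(a_x,a_y)\le d(x,y)+\delta$.
- **(F2)** $C_x^R$ lies within distance $\delta$ of $C_y$.
- **(F3)** Geodesics joining points of $C_x^R$ lie within distance $\delta$ of $C_x$.
- **(F4)** There is a $\delta$-isometric map $\Theta_x\colon C_x^R\to\mathbb R^i\times Z_x$ with $(i,Z_x)$ admissible.

The following lemma allows us to raise the order. We write $\pi$ for the $Z$-component of a map $\Theta$ into $\mathbb R^i\times Z$.

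**Lemma 3.4.** *For all $i,D,\eta$, there is $\beta>0$ with the following property. Let $K\subset X$ have diameter at most $D$. Let $\Theta\colon K\to\mathbb R^i\times Z$ be $\beta$-isometric with $(i,Z)$ admissible, let $z\in Z$, and put $f(b)=\sqrt{1+d^2(\pi b,z)}$. Suppose that, for all $b,b'\in K$, there is $c\in K$ with*
$$d(c,\gamma_{bb'}(1/2))\le\beta,\qquad|f(b)+f(b')-2f(c)|\le\beta.$$
*Then $K$ has an $\eta$-isometric map into $\mathbb R^{i+1}\times Z'$ for some admissible $(i+1,Z')$.*

*Proof.* Take counterexamples $K_l$ with $\beta_l\to0$, and pass to ultralimits based at points $b_l\in K_l$ and their images. By (T1), the limit $K_\infty$ is compact, and there are maps $K_l\to K_\infty$ whose additive distortion tends to zero along the ultrafilter. It therefore suffices to embed $K_\infty$ isometrically in a space of the required form.

The set $K_\infty$ embeds as a convex subset of $\mathbb R^i\times Z_\infty$, and $(i,Z_\infty)$ is admissible. Its projection $Y\subset Z_\infty$ is convex. The functions $\sqrt{1+d^2(\cdot,z_l)}-f_l(b_l)$ converge to a $1$-Lipschitz function $g$ on $Z_\infty$ that is affine on $Y$.

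Suppose first that $d(\pi_lb_l,z_l)$ has a finite ultralimit. Then $g$ is strictly convex by (2.2). Hence $Y$ is a point and $K_\infty$ embeds in $\mathbb R^i$.

Otherwise, the segments towards $z_l$ converge to mutually asymptotic rays $c_p$, $p\in Y$, along which $g$ decreases at unit speed. Let $\alpha,\alpha'$ be the angles of $c_p,c_q$ with $[p,q]$, and let $v$ be the slope of $g$ from $p$ to $q$. We have $g-g(p)\le d(\cdot,c_p(1))-1$. The first variation formula thus gives $v\le-\cos\alpha$, and likewise $-v\le-\cos\alpha'$. Hence $\alpha+\alpha'\ge\pi$, and equality holds throughout by Theorem 2.3. The resulting flat half-strip shows that
$$d^2(c_p(s),c_q(t))=\varrho^2(p,q)+\big(g(p)-s-g(q)+t\big)^2,\tag{3.1}$$
where $\varrho^2(p,q)=d^2(p,q)-(g(p)-g(q))^2$.

By (3.1), $\varrho$ is a pseudometric. It scales linearly along geodesics of $Y$, so the quotient $Y/\varrho$ is geodesic. Again by (3.1), the map
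$$(u,[p])\mapsto\big(c_p(g(p)+u+l)\big)_l$$
embeds $\mathbb R\times(Y/\varrho)$ isometrically in an ultralimit of $Z_\infty$. The completion $Z'$ of $Y/\varrho$ is therefore a Hadamard space. Since $Z_\infty$ is not a point, $\mathbb R^i\times Z_\infty$ is thin, and so is $\mathbb R^{i+1}\times Z'$. Finally, $p\mapsto(g(p),[p])$ embeds $Y$ isometrically in $\mathbb R\times Z'$. ∎

We can now carry out the iteration described in the introduction.

**Proposition 3.5.** *For all $R,\delta>0$, there is an $(R,\delta)$-field of order $m$.*

*Proof.* For order $0$, take $C_x=X$ and $a_x=x$. Assume that fields of order $i$ exist for all parameters. Given $D\ge1$ and $\eta\in(0,1)$, we construct a $(D,\eta)$-field of order $i+1$.

*Parameters.* Take $\beta$ from Lemma 3.4 for $i,2D,\eta$. Choose $M$ such that every subset of a $D$-ball has a $\beta/8$-dense subset of at most $M$ points. Put $s=\beta/(8M^2)$ and $\theta=\eta/(4D+2)$. Choose $\lambda>0$, and then $\varepsilon>0$, such that $\kappa=\varepsilon+(D+1)/\lambda$ satisfies
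$$(2D+1)\kappa\le\theta s,\qquad\lambda\varepsilon\le\eta/2.$$
Take $\mu_x$ and $S$ from Proposition 3.1 for $D$ and $\varepsilon$.

Finally, take an $(R,\delta)$-field of order $i$. We write $o(1)$ for quantities that tend to zero uniformly as $R\to\infty$ and $\delta\to0$, with the preceding parameters fixed. A point is *close to $C_x$* if its distance from $C_x$ is $o(1)$ and its distance from $a_x$ is bounded independently of $x,R,\delta$. By (F1) and (F2), such a point is also close to $C_z$ when $d(x,z)\le S+D$. By (F3) and (2.1), geodesics between such points stay close to $C_x$.

*Construction.* For $z\in\mathcal N$, define
$$f_z(b)=\inf_{c\in C_z^R}\Big\{\sqrt{1+d^2(\pi_zc,\pi_za_z)}+d(b,c)\Big\}.$$
This function is $1$-Lipschitz on $X$. On $C_z^R$ it agrees up to $\delta$ with $\sqrt{1+d^2(\pi_z\,\cdot\,,\pi_za_z)}$. Since $\Theta_z$ almost preserves geodesics, $f_z$ is convex up to an error $o(1)$ along geodesics close to $C_z$. Put
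$$G_x=\sum_z\mu_x(z)f_z+\frac{d^2(\cdot,a_x)}{2\lambda},\qquad g_x=\inf_{C_x}G_x,$$
and
$$C'_x=\{b\in C_x:G_x(b)\le g_x+s\}.$$
Choose $a'_x\in C_x$ with $G_x(a'_x)\le g_x+\delta$, and write $K_x=C'_x\cap B(a'_x,D)$. Because of the quadratic term, $C'_x$ lies at bounded distance from $a_x$.

Apply approximate convexity and (2.2) on a short initial part of $[a'_x,b]$. This gives, for $b$ close to $C_x$,
$$G_x(b)\ge g_x+\frac{d^2(b,a'_x)}{2\lambda}-o(1).\tag{3.2}$$
For $d(x,y)\le D$, inequality (2.3) shows that $G_x-G_y$ is Lipschitz with constant $\varepsilon+d(a_x,a_y)/\lambda\le\kappa$.

*Verification of (F1).* Let $t=d(a'_x,a'_y)$. Adding the two instances of (3.2) yields
$$t^2/\lambda\le t\big(\varepsilon+d(a_x,a_y)/\lambda\big)+o(1).$$
Hence $t\le d(x,y)+\eta/2+o(1)$.

*Verification of (F2).* Let $b\in K_x$. Then $d(b,a'_y)\le2D+1$, and therefore
$$G_y(b)\le G_y(a'_y)+G_x(b)-G_x(a'_y)+(2D+1)\kappa\le g_y+(1+\theta)s+o(1).$$
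Move $b$ the fraction $\theta$ of the way towards $a'_y$. The resulting point is close to $C_y$, and its $G_y$-value is at most $g_y+(1-\theta^2)s+o(1)$. It is thus within $o(1)$ of $C'_y$. Consequently $d(b,C'_y)\le\eta/2+o(1)$.

*Verification of (F3).* A point $c$ on a geodesic between points of $K_x$ satisfies $G_x(c)\le g_x+s+o(1)$ and $d(c,a'_x)\le D$. Moving it any fixed positive fraction of the way towards $a'_x$ gives a point within $o(1)$ of $K_x$. Since the fraction is arbitrary, $d(c,K_x)=o(1)$.

*Verification of (F4).* For $b,b'\in K_x$, put
$$\Delta_z(b,b')=f_z(b)+f_z(b')-2f_z(\gamma_{bb'}(1/2)).$$
For $z$ in the support of $\mu_x$ we have $\Delta_z\ge-o(1)$. By the definition of $C'_x$,
$$\sum_z\mu_x(z)\Delta_z(b,b')\le2s+o(1).$$
Sum over all pairs in a $\beta/8$-dense subset of $K_x$ with at most $M$ points. We find one $z$ for which $\Delta_z\le\beta/4+o(1)$ on all these pairs. By (2.1), $|\Delta_z|\le3\beta/4+o(1)$ on all of $K_x\times K_x$.

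Now send each point of $K_x$ to a point of $C_z^R$ at distance $o(1)$, and compose with $\Theta_z$. For large $R$ and small $\delta$, Lemma 3.4 applies to this map and gives (F4) with $i+1$. ∎

### 3.3 Flat Discs

The sets in a field of order $m$ are almost Euclidean, but their shapes are arbitrary. We next replace them by round discs. Let $B^k(D)$ denote the ball of radius $D$ about $0$ in $\mathbb R^k$.

**Proposition 3.6.** *There is $L\ge1$, depending only on $m$, with the following property. For $r\ge1$, $D\ge Lr+1$ and $\eta\in(0,1)$, the space $X$ has a partition into at most $(m+1)^2$ classes. Each class $X'$ comes with an integer $k\le m$ and $\eta$-isometric maps $\psi_x\colon B^k(2D)\to X$, $x\in X'$, with images $F_x$, such that:*

1. *$\sup_xd(x,\psi_x(0))<\infty$;*
2. *if $x,y\in X'$ and $d(x,y)\le r$, then $d(\psi_x(0),\psi_y(0))\le Lr$, and $\psi_x(B^k(D))$ lies within distance $\eta$ of $F_y$.*

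*Proof.* Fix a large $\Lambda$, and put $\theta=(r+2)/\Lambda\le1/2$ and $\tau=\eta/5$. Then take an $(R,\delta)$-field of order $m$, with $o(1)$ as before. Let $K_x\subset\mathbb R^m$ be the closed convex hull of $\Theta_x(C_x\cap B(a_x,\Lambda))$. By (F3) and Carathéodory's theorem, every point of $K_x$ is within $o(1)$ of some $\Theta_x(b)$ with $d(b,a_x)\le\Lambda+o(1)$.

Let $T_x=K_x+B^m(\tau)$. Denote its centroid by $c_x$ and its covariance matrix by $\Sigma_x$. By [KLS, Thm. 4.1],
$$c_x+\Sigma_x^{1/2}B^m(1)\subset T_x\subset c_x+\Sigma_x^{1/2}B^m(m+1).\tag{3.3}$$

Let $d(x,y)\le r$. An isometry between subsets of $\mathbb R^m$ extends to $\mathbb R^m$. By compactness and (F2), we may therefore compose $\Theta_y$ with an isometry so that
$$|\Theta_x(b)-\Theta_y(b')|=d(b,b')+o(1)$$
for $b\in C_x$ and $b'\in C_y$ at bounded distance from $a_x$. This does not affect the construction.

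By (F1)–(F3), the homothety with center $\Theta_y(a_y)$ and ratio $1-\theta$ maps $K_y$ into an $o(1)$-neighborhood of $K_x$. It consequently maps $T_y$ into $T_x\cap T_y$. The same holds with $x$ and $y$ exchanged. Thus the uniform probability measures on $T_x$ and $T_y$ have $L^1$-distance at most $2m\theta$. Moreover, $\Sigma_x^{-1/2}(T_y-c_x)$ is bounded in terms of $m$, by (3.3). With $|u|_x^2=\langle\Sigma_xu,u\rangle$ and a constant $C=C(m)$, we obtain
$$|\langle c_x-c_y,u\rangle|\le C\theta|u|_x,\qquad|\langle(\Sigma_x-\Sigma_y)u,v\rangle|\le C\theta|u|_x|v|_x.\tag{3.4}$$
Since $|u|_x\le(2\Lambda+3)|u|$, it follows that $|c_x-c_y|\le Lr-1$ for a suitable $L=L(m)$.

Among the intervals $(2^jD,2^{j+1}D]$, $1\le j\le m+1$, choose one that contains no eigenvalue of $\Sigma_x^{1/2}$. Let $E_x$ be the span of the eigenvectors with eigenvalues above this interval, and let $k=\dim E_x$. We partition $X$ according to $(j,k)$. By (3.3), the disc of radius $2D$ about $c_x$ in $c_x+E_x$ lies in $T_x$. Identify $E_x$ with $\mathbb R^k$, and choose $\psi_x(u)\in C_x^R$ with
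$$|\Theta_x(\psi_x(u))-c_x-u|\le\tau+o(1).$$
These maps are $\eta$-isometric and satisfy (1) and the first part of (2).

Finally, let $x,y$ lie in the same class. Let $u\in E_x$ and $v\in E_y^\perp$ be unit eigenvectors of $\Sigma_x$ and $\Sigma_y$, with eigenvalues $\alpha^2$ and $\beta^2$. Then $\alpha\ge2\beta$ and $\beta\le2^{m+1}D$. If $C\theta\le1/2$, then (3.4) gives $|v|_x\le2\beta$, and hence
$$(\alpha^2-\beta^2)|\langle u,v\rangle|\le2C\theta\alpha\beta,\qquad|\langle c_x-c_y,v\rangle|\le2^{m+2}C\theta D.$$
In particular $|\langle u,v\rangle|\le2C\theta$. For large $\Lambda$, the disc of radius $D$ about $c_x$ in $c_x+E_x$ is therefore within $\tau$ of the disc of radius $2D$ about $c_y$ in $c_y+E_y$. This proves (2). ∎

### 3.4 Construction of the Cover

For nonempty sets $F,F'\subset X$, define the pseudometric
$$d_{z,W}(F,F')=\sup_{p\in B(z,W)}|d(p,F)-d(p,F')|.$$
A *$k$-disc at $z$* is the image of an $\eta$-isometric map $\psi\colon B^k(2D)\to X$ with $d(\psi(0),z)\le1$. The next lemma expresses that such discs depend on boundedly many parameters.

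**Lemma 3.7.** *There is $N_1=N_1(X)$ with the following property. For all $W,\tau>0$, there are $W'\ge W$ and $\lambda\in(0,\tau]$ such that the following holds for all large $D$ and small $\eta$, uniformly in $z$ and $k\le m$. The $k$-discs at $z$ can be divided into $N_1$ types so that, within each type, the $\lambda$-components for $d_{z,W'}$ have $d_{z,W}$-diameter at most $\tau$.*

*Proof.* Let $e_0,\dots,e_k$ be the vertices of a regular simplex in $\mathbb R^k$ with center $0$ and inradius $10$; for $k=0$, take $e_0=0$. Given a disc $F$ with parametrization $\psi$, choose $p_j\in\mathcal N$ within distance $1$ of $\psi(e_j)$. These points lie in $B(z,10m+3)$, so the number of possible tuples $(p_j)$ is bounded in terms of $X$.

Choose $q_j$ with $d(\psi(q_j),p_j)\le\min\{1,d(F,p_j)+\eta\}$. Then $|q_j-e_j|\le3$. Dilate the simplex $(q_j)$ about its centroid by the factor $W+2$. The new simplex contains $B^k(2W+4)$. Let $v_j$ be the images of its vertices under $\psi$. They lie in $B(z,W'-2)$, where $W'=(W+2)(10m+6)+7$. We make two observations about discs $F,F'$ with the same tuple $(p_j)$.

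(a) If $d(v_j,v'_j)\le\tau/2$ for all $j$, then $d_{z,W}(F,F')\le\tau$, provided $\eta$ is small. Indeed, each point of $F\cap B(z,2W+2)$ is approximated by an iterated geodesic combination of the $v_j$, with error tending to zero with $\eta$. The same combination of the $v'_j$ approximates a point of $F'$. By (2.1), the two combinations are within $\tau/2$ of each other. The argument is symmetric in $F$ and $F'$.

(b) Given $\lambda'>0$, the inequality $d_{z,W'}(F,F')\le\lambda$ implies $d(v_j,v'_j)\le\lambda'$ for all $j$, provided $\lambda$ and $\eta$ are small. Otherwise an ultralimit gives two exactly flat, convex discs that agree in $B(z,W'-1)$ but have different vertices $v_j$. The points $\psi(q_j)$ and $\psi'(q'_j)$ are the unique nearest points to $p_j$ on these discs, so they agree. The centroids then agree as well. Since segments extend uniquely inside a flat disc, we get $v_j=v'_j$, a contradiction.

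Apply (T2) to $B(z,W')$ with diameter bound $\tau/2$, and let $\lambda'$ be the resulting constant. The type of $F$ records the tuple $(p_j)$ and, for each $j$, one of the $n_0+1$ sets that contains $v_j$. The number of types does not depend on $W$ or $\tau$. The claim follows from (b) and (a). ∎

We now assign to each point a nearby marker in $\mathcal N$, so that neighboring points use few markers.

**Theorem 3.8.** *Every tame Hadamard space has finite asymptotic dimension.*

*Proof.* Fix $r\ge1$ and put $\rho=Lr+10$. By (T1), there is a coloring $\chi\colon\mathcal N\to\{1,\dots,J\}$ in which distinct points at distance at most $2\rho$ have different colors. Call $z'$ a *successor* of $z$, and $z$ a *predecessor* of $z'$, if $d(z,z')\le\rho$ and $\chi(z)<\chi(z')$.

Start with $W_1=\tau_1=1$. Given $W_i,\tau_i$, take $W'_i,\lambda_i$ from Lemma 3.7 and set
$$W_{i+1}=W'_i+2\rho,\qquad\tau_{i+1}=\lambda_i/16.$$
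Apply Proposition 3.6 with $D$ large and $\eta\le\lambda_J/12$ small enough for all $J$ applications of the lemma. Fix one class $X'$.

For $z\in\mathcal N$ of color $i$, define pseudometrics on $X'$ by
$$d_z(x,y)=d_{z,W_i}(F_x,F_y),\qquad d'_z(x,y)=d_{z,W'_i}(F_x,F_y).$$
If $d(z,z')\le2\rho$ and $\chi(z)<\chi(z')$, then $d_z\le d'_z\le d_{z'}$. Let $V_z=\{y\in X':d(\psi_y(0),z)\le1\}$. For large $D$, Proposition 3.6 gives $d'_z(x,y)\le\eta$ whenever $y\in V_z$, $x\in X'$ and $d(x,y)\le r$.

Number the types at each $z$, and fix one index $c\le N_1$. The *cells at $z$* are the $\lambda_i$-components, for $d'_z$, of the points of $V_z$ whose discs have type $c$. They have $d_z$-diameter at most $\tau_i$.

*Enlarging the cells.* We proceed by decreasing color. For a cell $U$ at $z$, let $\widehat U\subset X'$ be the smallest set that contains the $r$-neighborhood of $U$ in $X'$ and every enlarged cell at a successor of $z$ that it meets. We claim that
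$$\widehat U\text{ lies within }d'_z\text{-distance }\lambda_i/3\text{ of }U.\tag{3.5}$$
This implies that the enlarged cells at $z$ have $d_z$-diameter at most $2\tau_i$ and mutual $d'_z$-distance at least $\lambda_i/3$.

Assume (3.5) for all higher colors. The successors $z_1,\dots,z_t$ of $z$ have distinct colors, and we list them by increasing color. Consider a chain of enlarged cells at $z_j,\dots,z_t$ in which consecutive cells meet. We show by downward induction on $j$ that its union has $d_{z_j}$-diameter at most $4\tau_{\chi(z_j)}$.

Subchains that avoid $z_j$ have $d'_{z_j}$-diameter at most $\lambda_{\chi(z_j)}/4$ by induction. They cannot join two different enlarged cells at $z_j$, so at most one such cell occurs. The diameter of the whole chain is thus at most $2\tau_{\chi(z_j)}+\lambda_{\chi(z_j)}/2\le4\tau_{\chi(z_j)}$. For $j=1$, this bounds the $d'_z$-diameter of any chain by $\lambda_i/4$. Adding $\eta\le\lambda_i/12$ proves (3.5).

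*Choosing markers.* We now proceed by increasing color. An enlarged cell at $z$ is *active* unless it is contained in an active enlarged cell at a predecessor of $z$. For $x\in X'$, let $M^c(x)$ be the set of those $z$ that have an active enlarged cell containing $x$.

Distinct points of $M^c(x)$ are more than $\rho$ apart. Otherwise, the cell at the successor would meet the cell at the predecessor, hence be contained in it, and so be inactive. By (3.5), each point of $M^c(x)$ is at distance less than $2$ from $F_x$. Points of $M^c(x)\cap B(\psi_x(0),2\rho)$ therefore give a $\rho/2$-separated subset of $B^k(5\rho/2)$. Comparing volumes, we get
$$|M^c(x)\cap B(\psi_x(0),2\rho)|\le11^m.\tag{3.6}$$

For each $y\in X'$, choose $z$ with $y\in V_z$. Let $c(y)$ be the type of its disc at $z$, and let $U$ be its cell. The set $\widehat U$ is contained in an active enlarged cell at a point $\nu(y)$, which is $z$ or a predecessor of $z$. Thus $d(\nu(y),\psi_y(0))\le\rho+1$, and the fibers of $\nu$ are uniformly bounded.

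If $x,y\in X'$ and $d(x,y)\le r$, then $x\in\widehat U$, and so
$$\nu(y)\in M^{c(y)}(x)\cap B(\psi_x(0),2\rho).$$
By (3.6), a set of diameter at most $r$ meets at most $(m+1)^2N_111^m$ fibers, counted over all classes. This number does not depend on $r$. ∎

## 4 Asymptotic Dimension of Hadamard Manifolds

We now pass from a finite bound to the exact value. Section 4.1 is independent of Section 3.

### 4.1 Lowering the Multiplicity

We consider a discrete metric space $V$ in one of two situations.

- **(A)** $V$ is a finitely generated group with a word metric, and $n=\operatorname{cd}V<\infty$.
- **(B)** $V$ is the vertex set, with the edge-path metric, of a uniformly contractible triangulated $n$-manifold $Y$ without boundary. The vertex degrees are bounded and $n\ge1$.

Uniform contractibility means that each $r$-ball contracts inside the concentric ball of a radius depending only on $r$.

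Let $C_k(V)$ be the free abelian group on $(k+1)$-tuples of points of $V$, with the usual boundary $\partial$. From now on, $\delta$ denotes the coboundary. In situation (B), we order $V$ and view $C_*(Y)$ as a subcomplex of $C_*(V)$.

**Definition 4.1.** A homomorphism $h\colon C_k(V)\to C_l(V)$ is *controlled* if, for every $B$, there is $R$ with the following property. For each tuple $\sigma$ of diameter at most $B$, the chain $h\sigma$ has $\ell^1$-norm at most $R$ and involves only points within distance $R$ of $\sigma$.

**Lemma 4.2.** *There are controlled maps $h\colon C_k(V)\to C_{k+1}(V)$ such that the controlled chain map $\Pi=\mathrm{id}-\partial h-h\partial$ vanishes in degrees above $n$. In situation (B), $\Pi$ takes values in $C_*(Y)$.*

*Proof.* In situation (A), $C_*(V)$ is a free resolution of $\mathbb Z$ over the group ring. Map it to a projective resolution of length $n$ and back. The composite $\Pi$ is equivariantly homotopic to the identity. There are only finitely many orbits of tuples of given degree and bounded diameter, so equivariant maps are controlled.

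In situation (B), let $\Pi$ be the identity on vertices. Define $\Pi\sigma$ inductively by filling $\Pi\partial\sigma$ in $Y$. Uniform contractibility bounds the support of the filling. Its norm can also be bounded, because balls of a given radius have finitely many isomorphism types. Put $h=0$ on vertices. Inductively, let $h\sigma$ be the cone from the first vertex of $\sigma$ over the cycle $\sigma-\Pi\sigma-h\partial\sigma$. ∎

The next lemma is the only place where the manifold property in (B) is used.

**Lemma 4.3.** *In situation (B), let $M\ge1$ be an integer. Every real $n$-cochain $a$ on $Y$ can be written as*
$$a=z+\delta e+a',$$
*where $z$ is integral and $\|a'\|_\infty\le1/M$. The supports of $z,e,a'$ lie within a distance of $\operatorname{supp}a$ that depends only on $M$ and $Y$.*

*Proof.* The dual graph of $Y$ is connected and infinite. Choose a maximal $2M$-separated set of its vertices, and form the Voronoi regions, breaking ties by a fixed order. Each region is connected, has radius at most $2M$, and has at least $M$ vertices.

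Choose a spanning tree in each region, and orient its $n$-simplices coherently along the tree. Let $A$ be the sum of $a$ over the region. Let $z$ take the value $\lfloor A\rfloor$ on one simplex and vanish on the others. Let $a'$ distribute $A-\lfloor A\rfloor$ equally over the region. Then $a-z-a'$ has sum zero. It is thus the coboundary of a cochain on the faces dual to the edges of the tree. In regions where $a=0$, all three cochains are taken to be zero. ∎

**Theorem 4.4.** *Suppose that $\operatorname{asdim}V<\infty$. Then $\operatorname{asdim}V\le n+1$ in situation (A), and $\operatorname{asdim}V\le n$ in situation (B).*

*Proof.* Suppose that $\operatorname{asdim}V\le N$, where $N\ge n+2$ in (A) and $N\ge n+1$ in (B). In particular $N\ge2$. It suffices to prove $\operatorname{asdim}V\le N-1$. Fix $r>0$.

*Step 1: finitely many model maps.* Let $\Delta$ be the simplex with vertices $0,\dots,N$. For an $(N+1)$-tuple of these labels, let $o$ be the sign of the permutation if all labels are distinct, and zero otherwise. This is a cocycle: $\delta o$ is alternating in $N+2$ arguments, which take only $N+1$ values.

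A labeling of the vertices of an ordered $(N-1)$-simplex induces an affine map into $\partial\Delta$. For each labeling and each integer $|j|\le2N+2$, fix a continuous map into $\partial\Delta$ that agrees with the affine map on the boundary and differs from it by degree $j$. For $j=0$, use the affine map itself.

Consider a labeled $N$-simplex with such integers $j_0,\dots,j_N$ on its faces. Its boundary maps to $\partial\Delta$ with degree $o+\sum_i(-1)^ij_i$. Whenever this degree is zero, fix an extension into $\partial\Delta$. If all $j_i$ also vanish, use the affine map.

There are finitely many model maps, including the affine maps in lower dimensions. Hence there is $\zeta=\zeta(N)>0$ such that, under each of them, points at $\ell^1$-distance at most $\zeta$ have images whose coordinates differ by less than $1/(N+1)$.

*Step 2: a first cover.* Choose $T\ge r$ with $2(N+1)r/T\le\zeta$. Take a uniformly bounded cover of $V$ by nonempty sets $U$ such that each $2T$-ball meets at most $N+1$ of them. Let $K$ be the simplicial complex whose simplices are the collections meeting a common $2T$-ball. It has dimension at most $N$.

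Define $p\colon V\to K$ by normalizing the coordinates $(T-d(x,U))_+$. If $d(x,y)\le r$, then $p(x)$ and $p(y)$ lie in a common simplex and $\|p(x)-p(y)\|_1\le\zeta$.

Order the vertices of $K$ and choose $x_U\in U$. Every simplex of $K$ now gives a tuple in $V$. Choose $B$ so that these tuples have diameter at most $B$, and so that $d(x,x_U)\le B$ whenever $U$ is a vertex of the smallest simplex containing $p(x)$. Let $R\ge1$ be a control constant for $h$ and $\Pi$ at diameter $B$ in degrees at most $N$. Put $R_0=B+2R$.

*Step 3: a much coarser cover.* Let $T_1$ be large compared with all preceding constants. Write $V=V_0\cup\dots\cup V_N$, where the $3T_1$-components of each $V_j$ are uniformly bounded. Put
$$\varphi_j(x)=(1-d(x,V_j)/T_1)_+,\qquad\Omega=\{x:\varphi_j(x)\ge1/2\text{ for all }j\}.$$
The $T_1$-components of $\{\varphi_j>0\}$ are uniformly bounded. Choose labels $\ell(x)$ with $x\in V_{\ell(x)}$, and let $c=\ell^*o$. This integral $N$-cocycle is the obstruction we have to remove.

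For $t$ uniformly distributed in $[0,1/4]^{N+1}$, let $\ell_t(x)$ be the smallest index maximizing $\varphi_j(x)-t_j$. Define
$$\omega=\mathbb E\,\ell_t^*o,$$
$$a(x_0,\dots,x_{N-1})=\mathbb E\sum_{i=0}^{N-1}(-1)^i\,o(\ell_tx_0,\dots,\ell_tx_i,\ell x_i,\dots,\ell x_{N-1}).$$
The prism identity gives
$$\delta a=c-\omega,\qquad\|a\|_\infty\le N.\tag{4.1}$$

On tuples of diameter at most $R_0$, we have two further facts. First, if $T_1\ge4R_0$, then $c$, $\omega$ and $a$ vanish unless the tuple lies in $\Omega$. Indeed, a nonzero value requires all labels to occur, and label $j$ can only occur at a point where $\varphi_j\ge3/4$. Second,
$$|\omega|\le16(N+1)^2R_0/T_1.\tag{4.2}$$
Indeed, $\ell_t(x_0)\ne\ell_t(x_1)$ requires two of the numbers $\varphi_j(x_0)-t_j$ to be within $2R_0/T_1$ of each other. For large $T_1$, it follows that $|h^*\omega|\le1$ on $K$.

*Step 4: a bounded integral primitive.* Every cochain $u$ satisfies
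$$u-\Pi^*u=\delta h^*u+h^*\delta u.$$
Since $N>n$, the integral cochain $w=h^*c$ satisfies $\delta w=c$. Applying the same identity to $a$ and using (4.1), we get
$$w+\delta h^*a=a-\Pi^*a+h^*\omega.\tag{4.3}$$

If $N-1>n$, then $\Pi^*a=0$, and we put $z=e=a'=0$. Otherwise we are in situation (B) with $N-1=n$. In that case, we decompose $a|_Y=z+\delta e+a'$ by Lemma 4.3 with $M=\lceil R\rceil$. In both cases, (4.3) becomes
$$w+\Pi^*z+\delta f=a+h^*\omega-\Pi^*a',\qquad f=h^*a+\Pi^*e.$$
On $K$, the right-hand side has absolute value at most $N+2$. Now round $f$ and define
$$w'=w+\Pi^*z+\delta\lfloor f\rfloor.$$
This cochain is integral. Since $\Pi$ vanishes in degree $N$, we have $\delta\Pi^*z=0$, and hence $\delta w'=c$. An $(N-1)$-simplex has $N$ facets, so rounding changes $\delta f$ by at most $N$. Therefore
$$|w'|\le2N+2\quad\text{on }K.\tag{4.4}$$

Moreover, $w'$ vanishes on simplices of $K$ farther than some $R_1$ from $\Omega$. By Lemmas 4.2 and 4.3, $R_1$ does not depend on $T_1$. We may thus assume $T_1>2(R_1+2B)+r$.

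*Step 5: the new cover.* Label each vertex $U$ of $K$ by $\ell(x_U)$. Define $g\colon K\to\partial\Delta$ affinely on the $(N-2)$-skeleton. On each $(N-1)$-simplex $\sigma$, use the model map with $j=-w'(\sigma)$, which is available by (4.4). On the boundary of each $N$-simplex the degree is $c-\delta w'=0$, so the model extensions apply. Put $G=g\circ p$.

We claim that $G_j(x)>0$ implies $\varphi_j(x)>0$. Consider the smallest simplex containing $p(x)$. If $w'$ vanishes on all of its $(N-1)$-dimensional faces, then $g$ is affine on it. One of its vertices then has label $j$, so $d(x,V_j)\le B$. Otherwise, $d(x,\Omega)\le R_1+2B$. In both cases the claim follows from the choice of $T_1$.

Assign to each $x$ a new label $j$ with $G_j(x)\ge1/(N+1)$. By the claim, the $r$-components of the new label classes form a uniformly bounded cover. Let $A$ have diameter at most $r$ and let $x\in A$. Since $G(x)\in\partial\Delta$, some coordinate $G_j(x)$ vanishes. By the choice of $\zeta$, we have $G_j<1/(N+1)$ on $A$, so this label does not occur on $A$. The set $A$ meets at most one component of each remaining label, hence at most $N$ members of the cover. ∎

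### 4.2 Main Theorem and Applications

We are now ready to combine the two parts.

**Theorem 4.5.** *Let $\mathcal M$ be an $n$-dimensional Hadamard manifold whose sectional curvature is bounded below. Then $\operatorname{asdim}\mathcal M=n$.*

*Proof.* We may assume $n\ge1$. By Example 2.5 and Theorem 3.8, the asymptotic dimension is finite. The triangulation of Theorem 2.6 is uniformly contractible, because balls in $\mathcal M$ are convex. Theorem 4.4 therefore gives $\operatorname{asdim}\mathcal M\le n$.

We include the standard argument for the lower bound. If $\operatorname{asdim}\mathcal M<n$, there is a uniformly bounded, locally finite open cover of multiplicity at most $n$. Choose a subordinate partition of unity $(\lambda_U)$ and points $x_U\in U$. Let $b(x)$ minimize $\sum_U\lambda_U(x)\,d^2(\cdot,x_U)$. The map $b$ is continuous and at bounded distance from the identity. It is thus properly homotopic to the identity, and hence surjective. But the minimizer depends smoothly on the weights, so the image of $b$ lies in countably many smooth images of simplices of dimension less than $n$. These have measure zero, a contradiction. ∎

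**Corollary 4.6.** *The fundamental group of a closed Riemannian $n$-manifold of nonpositive sectional curvature has asymptotic dimension $n$.*

*Proof.* The group is quasi-isometric to the universal cover, to which Theorem 4.5 applies. ∎

The following consequences concern groups beyond the Riemannian setting.

**Corollary 4.7.**

1. *The fundamental group of a closed triangulated aspherical $n$-manifold has asymptotic dimension $n$ or $\infty$.*
2. *If $G$ has a finite classifying space and finite asymptotic dimension, then*
$$\operatorname{cd}G\le\operatorname{asdim}G\le\operatorname{cd}G+1.$$
*In particular, this holds for torsion-free groups acting properly and cocompactly by isometries on a proper finite-dimensional Hadamard space.*

*Proof.* In (1), the universal cover is contractible and cocompact, hence uniformly contractible. Both (1) and the inequalities in (2) now follow from Theorems 2.2 and 4.4. The groups in the last assertion have finite classifying spaces [On]. They have finite asymptotic dimension by Example 2.5 and Theorem 3.8. ∎

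**Example 4.8.** Let $\mathrm{Mod}_g$ be the mapping class group of a closed orientable surface of genus $g\ge2$. It has finite asymptotic dimension [BBF]. It also has a finite-index subgroup with a finite classifying space and cohomological dimension $4g-5$ [Ha]. Corollary 4.7 gives
$$4g-5\le\operatorname{asdim}\mathrm{Mod}_g\le4g-4.$$

## 5 Conclusions

We have shown that asymptotic dimension equals topological dimension for Hadamard manifolds of bounded curvature, and in particular for universal covers of closed nonpositively curved manifolds. For other groups of finite type and finite asymptotic dimension, our method leaves two possible values. We do not know whether the larger one occurs; excluding it by this method would require a substitute for Lemma 4.3. The diameters of our covers are not controlled linearly in the scale, so we obtain no bound on the Assouad–Nagata dimension. Finally, both parts of the proof use the lower curvature bound, and we make no claim without it.

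## References

[AB] S. Adams, W. Ballmann, Amenable isometry groups of Hadamard spaces, *Math. Ann.* 312 (1998).

[At] O. Attie, Quasi-isometry classification of some manifolds of bounded geometry, *Math. Z.* 216 (1994).

[Ba] M. Bačák, *Convex Analysis and Optimization in Hadamard Spaces*, De Gruyter, 2014.

[BBF] M. Bestvina, K. Bromberg, K. Fujiwara, Constructing group actions on quasi-trees and applications to mapping class groups, *Publ. Math. IHÉS* 122 (2015).

[BCGO] M. Blufstein, V. Chepoi, H. Gui, D. Osajda, Assouad–Nagata dimension of systolic complexes with almost flat intervals, arXiv:2611.05763.

[BD] G. Bell, A. Dranishnikov, Asymptotic dimension, *Topology Appl.* 155 (2008).

[BDG] J.-D. Boissonnat, R. Dyer, A. Ghosh, Delaunay triangulation of manifolds, *Found. Comput. Math.* 18 (2018).

[BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

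[BHS] J. Behrstock, M. Hagen, A. Sisto, Asymptotic dimension and small-cancellation for hierarchically hyperbolic spaces and groups, *Proc. Lond. Math. Soc.* 114 (2017).

[BL] S. Buyalo, N. Lebedeva, Dimensions of locally and asymptotically self-similar spaces, *St. Petersburg Math. J.* 19 (2008).

[BLR] A. Bartels, W. Lück, H. Reich, Equivariant covers for hyperbolic groups, *Geom. Topol.* 12 (2008).

[Bo] B. Bowditch, Bilipschitz triangulations of Riemannian manifolds, preprint, 2020.

[CG] G. Carlsson, B. Goldfarb, On homological coherence of discrete groups, *J. Algebra* 276 (2004).

[CL] P.-E. Caprace, A. Lytchak, At infinity of finite-dimensional CAT(0) spaces, *Math. Ann.* 346 (2010).

[Dr] A. Dranishnikov, Cohomological approach to asymptotic dimension, *Geom. Dedicata* 141 (2009).

[Ge] S. Gersten, Bounded cocycles and combings of groups, *Internat. J. Algebra Comput.* 2 (1992).

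[GK] E. Guentner, J. Kaminker, Exactness and uniform embeddability of discrete groups, *J. London Math. Soc.* 70 (2004).

[Gr] M. Gromov, Asymptotic invariants of infinite groups, in *Geometric Group Theory*, Vol. 2, Cambridge University Press, 1993.

[Ha] J. Harer, The virtual cohomological dimension of the mapping class group of an orientable surface, *Invent. Math.* 84 (1986).

[JL] M. Jørgensen, U. Lang, Geodesic spaces of low Nagata dimension, *Ann. Fenn. Math.* 47 (2022).

[Ka] S. Kakutani, On equivalence of infinite product measures, *Ann. of Math.* 49 (1948).

[KLS] R. Kannan, L. Lovász, M. Simonovits, Isoperimetric problems for convex bodies and a localization lemma, *Discrete Comput. Geom.* 13 (1995).

[KR] D. Kasprowski, H. Rüping, Long and thin covers for flow spaces, *Groups Geom. Dyn.* 11 (2017).

[LS] U. Lang, T. Schlichenmaier, Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions, *Int. Math. Res. Not.* (2005).

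[On] P. Ontaneda, Cocompact CAT(0) spaces are almost geodesically complete, *Topology* 44 (2005).

[PS] P. Papasoglu, E. Swenson, Asymptotic dimension of 3-dimensional CAT(0) manifolds, arXiv:2609.01819.

[Sa] M. Sapir, A Higman embedding preserving asphericity, *J. Amer. Math. Soc.* 27 (2014).

[SBH] M. Silva Louzeiro, R. Bergmann, R. Herzog, Fenchel duality and a separation theorem on Hadamard manifolds, *SIAM J. Optim.* 32 (2022).

[Wr] N. Wright, Finite asymptotic dimension for CAT(0) cube complexes, *Geom. Topol.* 16 (2012).

[Y1] G. Yu, The Novikov conjecture for groups with finite asymptotic dimension, *Ann. of Math.* 147 (1998).

[Y2] G. Yu, The coarse Baum–Connes conjecture for spaces which admit a uniform embedding into Hilbert space, *Invent. Math.* 139 (2000).
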